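\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\tB}{\widetilde B}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\one}{\mathbf 1}
\newcommand{\fr}[1]{\langle #1\rangle}

\newtheorem*{mA}{Theorem \ref{thm:local}}
\newtheorem*{mB}{Proposition \ref{prop:rel}}
\newtheorem*{mC}{Theorem \ref{thm:smooth}}
\newtheorem*{mD}{Theorem \ref{thm:vw}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
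\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Discrete Torsion and the Vafa-Witten Conjecture in Gromov-Witten Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Vafa and Witten predicted that the orbifold $[T^6/\Z_2\times\Z_2]$ with discrete torsion is equivalent to a deformation with $64$ nodes carrying a flat $B$-field. We prove the resulting equality of Gromov-Witten invariants in every genus and every nonzero degree, for this example and for symmetric determinantal double covers of projective threefolds in general. The main step is a crepant resolution statement with discrete torsion, for smoothings of transverse $A_{n-1}$ singularities with split normal cone in any dimension. We verify it on a local model and then glue.
\end{abstract}

\maketitle
\tableofcontents

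\section{Introduction}

\subsection{Summary of Results}

This paper combines two ideas from orbifold Gromov-Witten (GW) theory.
\begin{description}
\item[Discrete torsion] A class in $H^2(G,U(1))$, or more generally a flat gerbe, twists the GW theory of a quotient by $G$. The twisted theory is expected to describe a deformation of the singularities, where the untwisted theory describes a resolution.
\item[Gluing] A comparison between two GW theories should follow from a comparison near the locus where the targets differ.
\end{description}
Let $X$ be an orbifold with transverse $A_{n-1}$ singularities along $B$, and let $Y$ be a smoothing. The two spaces differ only near $B$. We compactify the two neighborhoods to bundles $P_X$ and $P_Y$ over $B$, with the same divisor $D$ at infinity. Our results are arranged as in Figure \ref{fig}.

\begin{figure}[h]
\[
\begin{array}{ccccc}
GW(P_Y)&\xrightarrow{\ \text{invert gluing}\ }&GW(P_Y,D)&\xrightarrow{\ \text{glue}\ }&GW(Y)\\[4pt]
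\Big\updownarrow{\scriptstyle\ \text{Thm.\ \ref{thm:local}}}&&
\Big\updownarrow{\scriptstyle\ \text{Prop.\ \ref{prop:rel}}}&&
\Big\updownarrow{\scriptstyle\ \text{Thm.\ \ref{thm:smooth}}}\\[8pt]
GW(P_X)&\xrightarrow{\ \text{invert gluing}\ }&GW(P_X,D)&\xrightarrow{\ \text{glue}\ }&GW(X)
\end{array}
\]
\caption{Plan of the proof. Every theory is twisted by a flat gerbe.}\label{fig}
\end{figure}

There are two hypotheses, made precise in Section \ref{sec:smoothings}. The normal cone of $B$ must be \emph{split}. The gerbe on $Y$ must be \emph{admissible}: its value on each vanishing cycle is an $n$th root of unity other than $1$.

\begin{mA}
The twisted GW theories of $P_X$ and $P_Y$ are isomorphic in all genera.
\end{mA}

The isomorphism is an explicit finite Fourier transform, and it matches the two localization formulas term by term. No analytic continuation is needed.

\begin{mB}
The same isomorphism identifies the theories relative to $D$.
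\end{mB}

\begin{mC}
For a split $A_{n-1}$-smoothing with an admissible gerbe, there is an isomorphism between the twisted orbifold cohomologies of $X$ and $Y$ which identifies all twisted descendant invariants in all genera.
\end{mC}

The dimension is arbitrary, and the vanishing cycles may have monodromy along $B$. This monodromy is what appears on $X$ as discrete torsion. Both $B$ and $Y$ may themselves be orbifolds, so the theorem can be iterated. Doing so gives our main result.

\begin{mD}
Let $Y$ be the nodal double cover $w^2=\det q$ of a smooth projective threefold, where $q$ is a general symmetric matrix as in Section \ref{sec:covers}. Let $X$ be the orbifold double cover defined by a general diagonal matrix. In every genus and nonzero degree, the GW invariants of $X$ with spin discrete torsion equal those of $Y$ twisted by the spin gerbe of $q$.
\end{mD}

For $3\times3$ matrices on $(\PP^1)^3$, the orbifold is $[E_1\times E_2\times E_3/\Z_2\times\Z_2]$ and $Y$ has $64$ nodes. This is the example of Vafa and Witten. The theorem also applies to the octic double solid with $84$ nodes and to the Artin-Mumford threefold. We show that the twisted invariants of the latter are, in all genera, rescaled invariants of $\PP^3$ (Corollary \ref{cor:examples}).

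\subsection{Context and Motivation}

The crepant resolution conjecture \cite{BG} compares the GW theory of a Gorenstein orbifold with that of a crepant resolution. For results in the toric and type $A$ settings see \cite{CIJ,CI,Ro,Zh}. Cavalieri and Ross \cite{CR} proposed to prove such comparisons by matching disk and vertex contributions and then gluing, and they did so for a $\Z_2$ quotient of the resolved conifold. With Brini they extended the open statement to $A_n$ singularities \cite{BCR}. We use their strategy. The edge computation of Section \ref{sec:short} is the counterpart, in families, of their comparison of disk invariants.

Discrete torsion leads outside this framework. Vafa and Witten \cite{VW} found that it changes the Hodge numbers $(h^{1,1},h^{2,1})$ of $[T^6/\Z_2\times\Z_2]$ from $(51,3)$ to $(3,51)$. The smoothing has $115$ complex moduli, and they explained the missing $64$ by proposing that the twisted theory lives on a threefold with $64$ nodes. Aspinwall, Morrison and Gross \cite{AMG} traced the persistence of such nodes to torsion in homology. Ruan \cite[Section 6.2]{Ru} formulated a general conjecture relating twisted orbifold cohomology to desingularizations, and Pan, Ruan and Yin \cite{PRY} constructed twisted GW invariants with this question in view.

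More recently, nodal threefolds with torsion $B$-fields have been studied through mirror symmetry \cite{KKSS,LLRS,Sc}. The expectation that the Vafa-Witten orbifold deforms to such a background is restated in \cite[Section 6.3]{KKSS}. By the \emph{Vafa-Witten conjecture} we mean the equality of GW invariants that follows from this expectation. We know of no earlier proof of it. We do not treat $\Z_2\times\Z_2$ orbifolds that are not double covers, nor smoothings with non-split normal cone.

Several of our tools are adapted from earlier work. The grouping of fixed curves into unbroken chains is from \cite{OP}. Proposition \ref{prop:dual} is a case of the gerbe duality studied in \cite{AJT,TT}. Proposition \ref{prop:rel} follows the relative/absolute correspondence of \cite{MP,CDH}, with tangency conditions as in \cite{Ga}. Lemma \ref{lem:blow} is a dimension count of the kind used in \cite{Hu,LR}. We prove the versions that we need.

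\subsection{Organization of the Paper}
Section \ref{sec:prelim} sets up twisted invariants and the local models. Sections \ref{sec:vertex} and \ref{sec:edge} compare vertex and edge contributions, and Section \ref{sec:local} deduces the local correspondence. Section \ref{sec:glue} glues it into a global one. Section \ref{sec:vw} proves the Vafa-Witten conjecture.

\section{Preliminaries}\label{sec:prelim}

\subsection{Twisted Invariants}

An \emph{orbifold} is a smooth Deligne-Mumford stack over $\C$ with projective coarse space. Generic stabilizers are allowed. The integral homology of a stack is that of its classifying space. Removing a substack of complex codimension at least two from an orbifold $Z$ does not change $H_2$. For a smooth divisor $E$ there is an exact sequence
\begin{equation}\label{gysin}
H_1(E)\to H_2(Z\setminus E)\to H_2(Z)\to H_0(E),
\end{equation}
whose first map sends a loop to its \emph{rim torus}, the normal circle bundle over it.

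A \emph{flat gerbe} on $Z$ is a cocycle representing a class
\[
\alpha\in H^2(Z,U(1))=\operatorname{Hom}(H_2(Z),U(1)).
\]
By transgression it defines a flat line bundle $\cL$ on the inertia stack $IZ$. We write $\cL_\xi$ for its fiber at an automorphism $\xi$. A twisted map $f$ with $k$ markings has a holonomy $\hol(f)\colon\bigotimes_i\cL_{\ev_i(f)}\to\C$, with the following properties \cite{PRY}.
\begin{itemize}
\item It is flat in families, including those that smooth nodes. It is multiplicative under gluing, through a canonical pairing $\cL_\xi\otimes\cL_{\xi^{-1}}\to\C$.
\item The bundle $\cL$ is trivial on the untwisted sector. If all markings are untwisted, $\hol(f)$ is the value of $\alpha$ on the class of $f$.
\item Constant maps give products $\cL_\xi\otimes\cL_{\xi'}\to\cL_{\xi\xi'}$. These define a twisted group algebra, in which the stabilizer acts on $\cL$ by conjugation.
\item For $c\in H^2(Z,\mathbb R)$, the gerbe $e^{2\pi ic}$ comes from the coarse space. It has trivial $\cL$ and holonomy $\exp(2\pi i\int f^*c)$.
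\end{itemize}
Put $\HH(Z)=H^*(IZ,\cL)$, with the age grading and the orbifold Poincar\'e pairing. The twisted invariants are
\[
\langle\psi^{a_1}\phi_1,\dots,\psi^{a_k}\phi_k\rangle^{Z,\alpha}_{g,\beta}
=\int_{[\cK_{g,k}(Z,\beta)]^{\vir}}\hol\Big(\prod_i\psi_i^{a_i}\ev_i^*\phi_i\Big).
\]
Here $\cK$ is the space of twisted stable maps \cite{AGV}, and the $\psi$ classes come from the coarse curve. If $\beta$ is a class on a space to which $Z$ maps, we sum over all classes with that image.

We use the splitting axiom \cite{AGV}, virtual localization \cite{GP,Liu}, the Grothendieck-Riemann-Roch formula of \cite{Ts}, and the degeneration formula \cite{AF}. Each is proved as an identity of virtual cycles, in which gluing is pullback along the diagonal of an inertia stack. By the first property above, each remains true after weighting by $\hol$, with the diagonal expanded in dual bases of $\HH$.

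In particular, consider a family with smooth total space carrying a flat gerbe, whose central fiber is a transverse union $Z_1\cup_DZ_2$. An invariant of the general fiber, with insertions from the total space, is a sum over splittings of the discrete data and over contact orders $d_1,\dots,d_\ell\in\Q_{>0}$. Each term is $\prod d_i/\ell!$ times a product of possibly disconnected relative invariants of $(Z_1,D)$ and $(Z_2,D)$, contracted by the pairing on $\HH(D)$.

We write $\fr x$ for the fractional part of $x$. We put $\one_x=1$ if $x\in\Z$ and $\one_x=0$ otherwise.

\subsection{Smoothings and Their Local Models}\label{sec:smoothings}

\begin{definition}
Let $n\ge2$. An \emph{$A_{n-1}$-smoothing} is a proper morphism $\cY\to\Delta$ from a smooth Deligne-Mumford stack to a smooth curve with local coordinate $t$, projective on coarse spaces, with the following property. It is smooth outside a closed substack $B\subset\cY_0$, and \'etale locally along $B$ there are coordinates in which
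\[
t=w^n-uv,\qquad B=\{u=v=w=0\}.
\]
\end{definition}

Let $Y$ be a nearby fiber. Let $X$ be the orbifold obtained from $\cY_0$ by replacing the transverse singularity $\C^2/\mu_n$ by $[\C^2/\mu_n]$. It contains a $\mu_n$-gerbe $\cB$ over $B$.

Give weight $2$ to the ideal of $B$ and weight $n$ to the Jacobian ideal $(u,v,w^{n-1})$ of $t$. This defines a global filtration, in which $(u,v,w)$ have weights $(n,n,2)$. The smoothing is \emph{split} if the associated weighted normal cone is a sum of line bundles $U\oplus U^{-1}\oplus W$, with $W^n\cong\cO_B$, on which the leading form of $t$ is $w^n-uv$. This holds whenever $\cY_0$ is given near $B$ by an equation $w^n=uv$ in sections of line bundles. Indeed, the leading form of $t$ is then a nowhere vanishing multiple of $w^n-uv$. \emph{All smoothings below are split.}

The Milnor fiber $\{uv=w^n-1\}$ has a vanishing cycle for each pair of distinct $n$th roots of unity $w_j,w_k$. A flat gerbe $\alpha_Y$ on $Y$ is \emph{admissible} if its value on every vanishing cycle is an $n$th root of unity different from $1$. Up to homotopy, $X\setminus\cB$ is an open subset of $Y$, and $H_2(X\setminus\cB)=H_2(X)$. So $\alpha_Y$ induces a flat gerbe $\alpha_X$ on $X$.

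The gerbe $\cB$ carries a line bundle $N$ with $N^n=U$. Its normal bundle in $X$ is $N_+\oplus N_-$, where $N_+=N$ and $N_-=N^{-1}\otimes W$. The local models are
\[
P_X=\PP_{\cB}(N_+\oplus N_-\oplus\cO),\qquad
P_Y=\{uv=w^n-\sigma^{2n}\}.
\]
The second is a hypersurface in the stacky $\PP(n,n,2,1)$-bundle over $B$ associated with $U\oplus U^{-1}\oplus W\oplus\cO$. Away from its zero section, $P_X$ is the hypersurface $uv=w^n$ in the same bundle. The two models therefore share the divisor $D=\{\sigma=0\}=\PP_\cB(N_+\oplus N_-)$ and its normal bundle. We record a curve class on either model by its image in $H_2(B,\Q)$ and its degree on $D$.

Through Section \ref{sec:rel} we fix the following data: a flat gerbe $\alpha_X$ on $\cB$, pulled back to $P_X$; an admissible flat gerbe $\alpha_Y$ on $P_Y$; and an isomorphism between them over $D$. Section \ref{sec:global} constructs these from the global data.

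\subsection{Localization}\label{sec:loc}

Let $T=\C^*$ act on $N_\pm$ with weights $\pm1$, and so on $(u,v,w)$ with weights $(n,-n,0)$. Let $\lambda$ be the equivariant parameter, and put
\[
\tau=\lambda+c_1(N)=\lambda+\tfrac1nc_1(U).
\]
Both models have the fixed loci $\cB_\pm=\PP(N_\pm)\cong\cB$ in $D$. The remaining, \emph{interior}, fixed locus is the zero section $\cB_0\cong\cB$ in $P_X$. In $P_Y$ it is the \'etale $\mu_n$-cover $\tB=\{u=v=0,\ w^n=\sigma^{2n}\}$ of $B$.

A $T$-fixed stable map consists of subcurves mapping to the fixed locus and of covers of orbit closures. Following \cite{OP}, we call an \emph{edge} a maximal chain of such covers in which the tangent weights at each node add up to zero. The localization formula has two ingredients.
\begin{itemize}
\item \textbf{Vertex integrals.} These are the twisted descendant invariants of a fixed locus $F$, with the extra factor $1/e_T(R\pi_*f^*N_F)$.
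\item \textbf{Edge integrals.} For a locus $\cE\subset\cK_{0,2}^T$ of edges marked at their ends, of given degree and tangent weights, these are
\[
\int_{[\cE]^{\vir}}\frac{\hol(\ev_1^*\phi\,\ev_2^*\phi')\,\psi_1^a\psi_2^{a'}}{e_T(N^{\vir})}.
\]
\end{itemize}
A node contributes $1/(-\psi-\psi')$ times the inverse of the pairing given by the vertex integral $\langle\phi,\phi',1\rangle_{0,0}$. An unmarked end of an edge receives the insertion $-\psi\cdot1$. Consequently, \emph{an isomorphism between the state spaces of the fixed loci that preserves units, vertex integrals and edge integrals preserves all equivariant descendant invariants.}

\subsection{A Mumford Relation}

Let $Z$ be an orbifold with a line bundle $M$ of nonzero $T$-weight, and let $m=c_1^T(M)$. Let $K=c_1(\omega_{\log})$ on the universal curve over $\cK_{g,k}(Z,\beta)$, and put $\Xi(m)=\exp\pi_*(K\log f^*m)$. Note that $\Xi(nm)=n^{2g-2+k}\,\Xi(m)$.

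\begin{lemma}\label{lem:mum}
If $M$ has ages $a_1,\dots,a_k$ at the markings, then
\[
\frac1{e_T(R\pi_*f^*(M\oplus M^{-1}))}=(-1)^{\chi(f^*M^{-1})}\,\Xi(m)\prod_i\ev_i^*m^{-\one_{a_i}}.
\]
\end{lemma}

\begin{proof}
By Serre duality, the left side is $(-1)^{\chi(f^*M^{-1})}e_T(R\pi_*(f^*M\otimes\omega))/e_T(R\pi_*f^*M)$. Replacing $\omega$ by $\omega_{\log}$ accounts for the product over markings. The class $K$ vanishes on markings and nodes, so Grothendieck-Riemann-Roch has no correction terms and gives
\[
\operatorname{ch}\big(R\pi_*(f^*M\otimes\omega_{\log})-R\pi_*f^*M\big)
=\pi_*\Big(e^{f^*m}(e^K-1)\frac K{e^K-1}\Big)=\pi_*(Ke^{f^*m}).
\]
The equivariant Euler class with this Chern character is $\Xi(m)$.
\end{proof}

\section{Vertex Contributions}\label{sec:vertex}

\subsection{The $B$-field and Discrete Torsion}

A fiber of $P_Y\to B$ contains $n$ curves $\ell_j=\{v=0,\ w=w_j\sigma^2\}\cong\PP(n,1)$, each of $D$-degree $1/n$. They form a $\PP(n,1)$-bundle $\Lambda$ over $\tB$, which maps to $P_Y$. Its section at infinity is $\cB\times_B\tB$. Let $\tilde\alpha$ be the restriction of $\alpha_Y$ to $\tB$, with flat line bundle $\widetilde\cL$, and put $\kappa=(n-1)/2$.

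\begin{lemma}\label{lem:kappa}
On $\Lambda$ we have $\alpha_Y\cong\tilde\alpha\cdot e^{2\pi i\kappa D}$.
\end{lemma}

\begin{proof}
A fiber $F$ of $P_Y$ is the union of the Milnor fiber and $[\PP^1/\mu_n]$. It is simply connected, and $H_2(F)$ is torsion free by \eqref{gysin}. We may therefore compute in $H_2(F)$ rationally.

The vanishing cycles are the classes $\pm(\ell_j-\ell_k)$. The divisor of $v$ shows that $\sum_k\ell_k$ is the class of the cover $\PP^1\to[\PP^1/\mu_n]$. The gerbe is trivial on this class, because on $D$ it is pulled back from $\cB$. Hence
\[
\alpha_Y(n\ell_j)=\prod_{k=1}^n\alpha_Y(\ell_j-\ell_k)=(-1)^{n-1},
\]
since by admissibility the factors are the $n$ distinct $n$th roots of unity. The fibers of $\Lambda$ are simply connected, with $H_2$ generated by $n\ell_j$. So $\alpha_Y\cdot e^{-2\pi i\kappa D}$ is trivial on the fibers and is pulled back from $\tB$.
\end{proof}

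Fix such an isomorphism and restrict it to infinity, where $\cO(D)=N^{-1}$. We obtain
\begin{equation}\label{iso}
\alpha_X\cong\tilde\alpha\cdot e^{-2\pi i\kappa c_1(N)}\qquad\text{on }\cB\times_B\tB.
\end{equation}
Let $\xi$ be an automorphism of a point of $\cB$, with image $\bar\xi$ in $B$. Call $\xi$ \emph{live} if it acts trivially on $W$, and \emph{dead} otherwise. A live $\xi$ fixes each sheet $j$ of $\tB$, so \eqref{iso} gives isomorphisms
\[
\theta_j\colon\cL_\xi\to\widetilde\cL_{j,\bar\xi}.
\]
They are compatible with products.

\begin{lemma}\label{lem:theta}
\begin{enumerate}
\item The $\theta_j$ restrict to the $n$ distinct characters of the algebra $\mathcal A=\bigoplus_{\zeta\in\mu_n}\cL_\zeta$. In particular,
\begin{equation}\label{orth}
\sum_j\theta_j(e)^{\pm1}=0\qquad\text{for }0\ne e\in\cL_\zeta,\ \zeta\ne1.
\end{equation}
\item Dead sectors do not contribute to $\HH(\cB)$.
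\item The $\theta_j$ define an $H^*(B)$-linear isomorphism $\theta\colon\HH(\cB)\to\HH(\tB)$ with $\theta(1)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The inclusion of $\ell_j$ is a twisted map with one marking, on $\cB_+$. Its monodromy is a generator $\zeta$ of $\mu_n$ independent of $j$. By Lemma \ref{lem:kappa}, its holonomy is $e^{2\pi i\kappa/n}\theta_j$. So on $\cL_\zeta$ we have $\theta_j/\theta_k=\alpha_Y(\ell_j-\ell_k)\ne1$ for $j\ne k$.

(2) By (1), $\mathcal A$ is the local system of functions on the fibers of $\tB$. A dead $\xi$ permutes the sheets nontrivially, so $\cL_\xi$ does not commute with $\mathcal A$. Thus the central subgroup $\mu_n$ acts nontrivially on $\cL_\xi$, and the sector has no cohomology.

(3) Push both local systems forward to $IB$. Over a live $\bar\xi$ their stalks are $\bigoplus_{\xi\mapsto\bar\xi}\cL_\xi$ and $\bigoplus_j\widetilde\cL_{j,\bar\xi}$. Up to rescaling rows and columns, $(\theta_j)$ is the character table of $\mu_n$. Elsewhere both stalks vanish.
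\end{proof}

\subsection{Comparison of Vertex Integrals}

\begin{proposition}\label{prop:dual}
Let $\Theta$ be a class on $\cK_{g,k}(B,\beta)$, and put $\deg N=\int_\beta c_1(N)$. Then
\[
\int_{[\cK(\cB)]^{\vir}}\Theta\,\hol\Big(\prod\ev_i^*\phi_i\Big)
=n^{2g-2}e^{-2\pi i\kappa\deg N}\int_{[\cK(\tB)]^{\vir}}\Theta\,\hol\Big(\prod\ev_i^*\theta\phi_i\Big).
\]
\end{proposition}

\begin{proof}
Let $Z$ be $\cB$ or $\tB$, so that $Z\to B$ is proper and \'etale. We first check that $\cK(Z)\to\cK(B)$ is flat and pulls back the virtual class to the virtual class.

Let $f\colon C\to B$ be a stable map. The total space of the versal deformation of $C$ retracts to $C$, so $f^*Z\to C$ extends over it. The twisted sections of this extension form a stack which is \'etale over the stack of twisted curves. It is proper and quasi-finite over the smooth versal base, and hence flat over it. Locally $\cK(Z)$ is the base change of this stack, and the relative obstruction theories agree. This proves the claim.

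Each side is therefore an integral over $\cK(B)$ against a weighted count of lifts of $f$. We may do this count at a point of the versal base where the curve is smooth, with $f$ replaced by a continuous map. So assume that $C$ is smooth, and that the monodromies $\bar\xi_i$ are live. Fix lifts $\xi_i$ and vectors $e_i\in\cL_{\xi_i}$. If $k=0$, add an auxiliary point with $e_1=1$.

By the degree condition for an $n$th root of $f^*U$, there is a unique $\zeta\in\mu_n$ such that $f$ lifts to $\cB$ with monodromies $(\zeta\xi_1,\xi_2,\dots,\xi_k)$. These lifts form a torsor under $H^1(|C|,\mu_n)$, where $|C|$ is the coarse curve, and each has $n$ automorphisms. Changing a lift by $\zeta'\in\mu_n$ across a simple closed curve $c$ changes its class by a torus. This multiplies the holonomy by the monodromy of $\cL_{\zeta'}$ along $c$. By Lemma \ref{lem:theta}(1), the resulting character of $H^1(|C|,\mu_n)$ is trivial exactly when $f^*\tB$ is trivial. If $f^*\tB$ is nontrivial, both counts vanish.

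Otherwise $f$ has $n$ lifts $f_j$ to $\tB$. Let $\hat f$ be one of the above lifts to $\cB$, and take $0\ne e\in\cL_\zeta$. By \eqref{iso}, for every $j$,
\[
\hol(\hat f)(ee_1\otimes e_2\otimes\dots\otimes e_k)
=e^{-2\pi i\kappa\deg N}\,\theta_j(e)\,\hol(f_j)(\theta_je_1\otimes\dots\otimes\theta_je_k).
\]
If $\zeta\ne1$, the count for $\cB$ with monodromies $\xi_i$ is empty, and the count for $\tB$ vanishes by \eqref{orth}. If $\zeta=1$, take $e=1$. The lifts to $\cB$ have total weight $n^{2g-1}$ and those to $\tB$ have total weight $n$, which gives the formula.
\end{proof}

Define an isomorphism $\Phi$ between the localized state spaces of the fixed loci as follows. It is the identity on $\HH(\cB_\pm)$. On a sector of $\cB_0$ where $N$ has age $a$, it is
\begin{equation}\label{Phi}
\Phi(\phi)=\theta(\varepsilon_a\phi),\qquad
\varepsilon_a=e^{\pi i(\fr{-na}-\fr{-a})}\,\frac{(n\tau)^{\one_{na}}}{n\,\tau^{\one_a}}.
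\end{equation}
Since $\varepsilon_0=1$, we have $\Phi(1)=1$.

\begin{proposition}\label{prop:vertex}
The map $\Phi$ preserves vertex integrals.
\end{proposition}

\begin{proof}
At $\cB_\pm$ the gerbes and the normal bundles agree in the two models. At the interior, the normal bundles are $N\oplus N_-$ and $U\oplus U^{-1}$.

We may replace $N_-$ by $N^{-1}$. Indeed, the formula of \cite{Ts} expresses $\operatorname{ch}R\pi_*f^*M$ universally in terms of the rational class $c_1(M)$ and the ages of $M$ at markings and nodes. For our two bundles these data differ only in dead sectors. Terms with a node in a dead sector integrate to zero, by the splitting axiom and Lemma \ref{lem:theta}(2).

Apply Lemma \ref{lem:mum} to $U$, and then Proposition \ref{prop:dual}. The vertex integral on $\tB$ with insertions $\Phi\phi_i$ becomes the integral on $\cB$ with insertions $\phi_i$ and the extra factor
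\[
(-1)^{\chi(f^*U^{-1})}\,e^{\pi i(n-1)\deg N}\,\Xi(\tau)\prod_ie^{\pi i(\fr{-na_i}-\fr{-a_i})}\ev_i^*\tau^{-\one_{a_i}}.
\]
By Riemann-Roch,
\[
\chi(f^*N^{-1})-\chi(f^*U^{-1})=(n-1)\deg N+\sum_i(\fr{-na_i}-\fr{-a_i}).
\]
So this factor is the one given by Lemma \ref{lem:mum} for $N$.
\end{proof}

\section{Edge Contributions}\label{sec:edge}

Every edge lies in a fiber over $B$, inside a level set of $w/\sigma^2$. There are two kinds.
\begin{itemize}
\item A \emph{short edge} joins the interior to $\cB_+$ or $\cB_-$. We write $d\in\Q_{>0}$ for its $D$-degree.
\item A \emph{long edge} joins $\cB_+$ to $\cB_-$. It covers an irreducible level set, or covers a fiber of $D$, or is a union of two short edges of equal degree. We write $2d$ for its $D$-degree.
\end{itemize}
In both cases the coarse source has tangent weight $\mp\lambda/d$ at $\cB_\pm$. By Lemma \ref{lem:theta}(2), only edges with live monodromy matter.

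\subsection{Short Edges}\label{sec:short}

\begin{proposition}\label{prop:short}
The map $\Phi$ preserves integrals over short edges.
\end{proposition}

\begin{proof}
A short edge is determined by its restriction to the complement of its interior end. For edges towards $\cB_+$, this restriction maps to the total space of $N^{-1}$. The base of that total space is $\cB$ in the case of $P_X$, and $\cB\times_B\tB$ in the case of $P_Y$. Edges towards $\cB_-$ are described in the same way. Hence the space of short edges in $P_Y$ is the $n$-sheeted cover, defined by $\tB$, of the space of short edges in $P_X$. The $\psi$ classes agree. We compare holonomies and normal bundles.

\emph{Holonomy.} In $P_X$, the holonomy of an edge is the canonical pairing $(e,e')$ of $e\in\cL_\xi$ at the interior end with $e'\in\cL_{\xi^{-1}}$ at the other end. We claim that its $j$th lift to $P_Y$ satisfies
\begin{equation}\label{holedge}
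\hol(\theta_je\otimes e')=e^{\pm2\pi i\kappa d}\,(e,e')\qquad\text{for an edge towards }\cB_\pm.
\end{equation}
For $\cB_+$ this is Lemma \ref{lem:kappa} together with the definition of $\theta_j$.

An edge towards $\cB_-$ can be glued to an edge towards $\cB_+$ of the same degree and inverse monodromy. The result is the limit, as $w\to w_j$, of the edges
\[
s\mapsto(u,v)=\big(s^{nd},\,(w^n-1)s^{-nd}\big).
\]
As $w\to\infty$ these tend to an edge in $D$, whose holonomy is the canonical pairing. The evaluation points stay in one fiber of $I\cB\to IB$, where $\mu_n$ acts trivially on $\cL$. So the two halves have inverse holonomies, and \eqref{holedge} follows.

If $e$ lies instead over another lift of $\bar\xi$, the sum over $j$ of the left side of \eqref{holedge} vanishes by \eqref{orth}. Such an insertion gives zero in $P_X$ as well.

\emph{Normal bundles.} Take an edge towards $\cB_+$, and put $\omega=\tau/d$. The tangent bundle relative to $B$ is an extension of two line bundles, tangent and normal to the image curve. Their equivariant Chern classes at the interior and outer ends are $(m_0\omega,m_\infty\omega)$, with $(m_0,m_\infty)$ as follows.
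\[
\begin{array}{c|cc}
&\text{tangent}&\text{normal}\\\hline
P_X&(d,-d)&(-d,-2d)\\
P_Y&(nd,-d)&(-nd,-2d)
\end{array}
\]
Each line bundle has an invariant frame on the open orbit, namely the Euler field or $\partial_w$. So $H^0$ has Chern roots $j\omega$ for the integers $m_\infty\le j\le m_0$, and $H^1$ has Chern roots $j\omega$ for the integers $m_0<j<m_\infty$. In particular $H^1$ has no fixed part. The ratio of the two Euler classes is
\[
\frac{e_T(N_Y^{\vir})}{e_T(N_X^{\vir})}
=\frac{\prod_{d<j\le nd}(j\omega)}{\prod_{d\le j<nd}(-j\omega)}
=(-1)^{\lceil nd\rceil-\lceil d\rceil}\frac{(n\tau)^{\one_{nd}}}{\tau^{\one_d}}.
\]
For an edge towards $\cB_-$ we replace $\tau$ by $-\tau$, which turns the ceilings into floors. By \eqref{Phi}, in the two cases
\begin{equation}\label{ratio}
\frac{e_T(N_Y^{\vir})}{e_T(N_X^{\vir})}=n\cdot e^{\pm2\pi i\kappa d}\cdot\varepsilon_{\fr{\pm d}}.
\end{equation}
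At the interior end of an edge towards $\cB_\pm$, the bundle $N$ has age $\fr{\pm d}$. So the three factors in \eqref{ratio} cancel the number of sheets, the holonomy factor in \eqref{holedge}, and the scalar in $\Phi$.
\end{proof}

\subsection{Long Edges}

Long edges move in families. A dimension count shows that their contributions are determined by what we have already computed.

\begin{proposition}\label{prop:long}
The integrals over long edges agree in $P_X$ and $P_Y$.
\end{proposition}

\begin{proof}
The spaces $\cE$ of long edges are unobstructed. On an irreducible edge, the relative tangent bundle is an extension of line bundles with $(m_0,m_\infty)$ equal to $(d,-d)$ and $(2d,-2d)$, so $H^1=0$. On a reducible edge, neither the $H^1$ of the two halves nor the fiber at the node has a fixed part.

The fixed part of $\pi_*f^*\cO(D)$ has rank zero or one, and has the section $f^*\sigma$. Components of $\cE$ where the rank is zero consist of edges in $D$. They contribute equally to the two models.

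On the other components, the fixed part is a line bundle. The zero scheme of $f^*\sigma$ is the smooth divisor $\cE_D$ of edges in $D$. A generator of this line bundle vanishes to order exactly $d$ at both ends of the edge. Taking its leading coefficients gives
\[
d\psi_1=\tau+[\cE_D],\qquad d\psi_2=-\tau+[\cE_D].
\]
Integrals over $\cE_D$ depend only on $D$, its gerbe and its normal bundle, so they agree. It remains to compare edge integrals without $\psi$ classes.

We use induction on $d$, whose denominator is bounded. Fix sectors of $\cB_+$ and $\cB_-$ that are joined by a rank one component. Consider the genus zero two-point invariant of fiber class and $D$-degree $2d$, whose insertions are the pushforwards of classes $\phi,\phi'$ from these sectors. It is an integral of $\phi,\phi'$ over the virtual cycle of maps whose markings are constrained to lie on $\cB_+$ and $\cB_-$.

The image of this cycle under evaluation has dimension at most that of the underlying sector of $B$. We compute the virtual dimension on an irreducible edge. It exceeds the dimension of that sector by
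\[
\#\big(\Z\cap(-d,d)\big)+\#\big(\Z\cap(-2d,2d)\big)-1\ \ge\ 1.
\]
So the invariant vanishes in both models.

Now localize. One term is the edge integral that we want, with $\phi$ and $\phi'$ multiplied by invertible Euler classes. All other terms involve only vertices, short edges, and long edges of smaller degree. They agree by Propositions \ref{prop:vertex} and \ref{prop:short} and by induction. Hence the remaining terms agree too.
\end{proof}

\section{The Local Correspondence}\label{sec:local}

\begin{theorem}\label{thm:local}
There is a graded $H^*(B)$-linear isomorphism $\Phi\colon\HH(P_X)\to\HH(P_Y)$, with $\Phi(1)=1$, which commutes with restriction to $D$ and with pushforward from $D$. It preserves all twisted descendant invariants.
\end{theorem}

\begin{proof}
By Section \ref{sec:loc} and Propositions \ref{prop:vertex}, \ref{prop:short} and \ref{prop:long}, the map \eqref{Phi} preserves all invariants in localized equivariant cohomology. It is compatible with $D$ because it is the identity on $\cB_\pm$. It is graded because, for $a\ne0$, the age in the fiber directions is $1$ on $P_X$ and $1-\one_{na}$ on $P_Y$. We must show that it has a non-equivariant limit.

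The $\C[\lambda]$-module $\HH_T(P_X)$ is spanned by pushforwards from $D$ and by the following three kinds of classes. In each case $\phi$ lies in a sector $\xi$ of $\cB$ where $N$ has age $a$.

\emph{Case $a=0$: the pullback of $\phi$ to the $\PP^2$-bundle.} Here $\bar\xi$ acts trivially on the fibers of $P_Y$. These are simply connected, so the local system on this sector of $P_Y$ is pulled back from $IB$. Take the class pulled back from $IB$ that restricts to $\phi$ on $\cB_+$. It restricts to $\phi$ on $\cB_-$, by transport along $D$, and to $\theta\phi$ on $\tB$, by transport along $\Lambda$. It is the required image.

\emph{Case $na\notin\Z$: the class $\phi$ on $\cB_0$.} The corresponding sector of $\tB$ is a whole component of $IP_Y$, and $\Phi\phi$ is a constant times $\theta\phi$.

\emph{Case $a\ne0$, $na\in\Z$: the class $\phi$ on $\cB_0$.} Pull $\theta\phi$ back to the corresponding sector of $\Lambda$ and push it forward to $P_Y$. The result restricts to $-n\tau\,\theta\phi$ on $\tB$ and to zero on $\cB_-$. This sector of $\Lambda$ meets $\cB_+$ in the lift of $\bar\xi$ of age zero, which is not $\xi$. The restriction to $\cB_+$ is a sum over the sheets, and it vanishes by \eqref{orth}. So the pushforward is a nonzero constant times $\Phi\phi$.

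Thus $\Phi$ maps $\HH_T(P_X)$ into $\HH_T(P_Y)$. Both are free $\C[\lambda]$-modules with perfect pairings, and $\Phi$ is an isometry which is invertible over $\C(\lambda)$. The inclusion is therefore an equality, and we may set $\lambda=0$.
\end{proof}

\section{Gluing Local Invariants}\label{sec:glue}

\subsection{Relative Invariants}\label{sec:rel}

\begin{proposition}\label{prop:rel}
The twisted relative descendant invariants of $(P_X,D)$ and $(P_Y,D)$ agree, when interior insertions are matched by $\Phi$ and relative insertions by the identity of $\HH(D)$.
\end{proposition}

\begin{proof}
Write $P$ for either model. Measure degree by $D$ plus a large multiple of an ample class on $B$. We compare connected invariants by induction on the degree, then the genus, then the number of interior insertions.

Fix the class $\beta$, the genus and the interior insertions. Let $\mathcal V$ be the finite dimensional space of relative insertions with contact order at most $D\cdot\beta$. With the weights $\prod d_i/\ell!$, the differences of the relative invariants form a polynomial $\Omega$ on the super vector space $\mathcal V$. We must show that $\Omega=0$.

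Degenerate $P$ to $P\cup_DR$, where $R$ is the projective completion of the normal bundle $N_D$. Let $D_\infty\subset R$ be the limit of $D$. Apply the degeneration formula to the absolute invariant with our interior insertions and any number of additional insertions $y$. Here $y$ is a formal combination of descendants of classes pushed forward from $D$, and we specialize these classes to $D_\infty$. By Theorem \ref{thm:local}, the absolute invariants of the two models agree, and so do all contributions from $R$.

By induction, the only terms that can differ have a single component in $P$, which carries the full degree, the full genus and all the original insertions. Each component in $R$ then has genus zero, a fiber class, and one relative marking. Let $x(y)\in\mathcal V$ be the generating series of such components. We obtain
\[
\Omega(x(y))=0.
\]
Since $\Omega$ is a polynomial, it suffices to show that the linear part of $x(y)$ is onto $\mathcal V$.

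The linear part counts genus zero fiber class maps with one interior marking $p$ and one relative marking, of contact order $d'$ say. Let $d>0$, and let $\delta$ lie in a sector of $D$ where $N_D$ has age $\fr d$. Take for $y$ the pushforward of
\[
\delta\prod_{0<j<d,\ j\in d+\Z}\big(j\psi+c_1(N_D)\big).
\]
The successive Taylor coefficients at $p$ of the equation of $D_\infty$ localize this class to the locus where that equation vanishes to order at least $d$.

In genus zero, every non-constant branch of the curve must lead to the unique relative marking. Hence $p$ cannot lie on a component contracted into $D_\infty$, since stability would require two such branches. The locus is therefore empty if $d'<d$.

If $d'=d$, the map has one component in the main level, totally ramified at $p$. The same observation shows that this component is totally ramified at the other end, so that there are no further levels. Nearby maps are given by expressions $s^d+c_1s^{d-1}+\cdots$, and the $c_i$ cut out the locus transversally. So the invariant is a nonzero rational multiple of the pairing with $\delta$, sector by sector.

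The linear part is thus triangular in $d$ with invertible diagonal blocks, and it is onto.
\end{proof}

\subsection{The Global Correspondence}\label{sec:global}

Both $X$ and, up to homotopy, $Y$ map to $\cY_0$.

\begin{theorem}\label{thm:smooth}
Let $\cY\to\Delta$ be a split $A_{n-1}$-smoothing. Let $\alpha_Y$ be an admissible flat gerbe on $Y$, and $\alpha_X$ the induced gerbe on $X$. There is a graded isomorphism $\Psi\colon\HH(X)\to\HH(Y)$, compatible with pullback from $H^*(\cY_0,\C)$, such that
\[
\langle\psi^{a_1}\phi_1,\dots,\psi^{a_k}\phi_k\rangle_{g,\beta}^{X,\alpha_X}
=\langle\psi^{a_1}\Psi\phi_1,\dots,\psi^{a_k}\Psi\phi_k\rangle_{g,\beta}^{Y,\alpha_Y}
\]
for all $g$, all $\beta\in H_2(\cY_0,\Q)$ and all insertions.
\end{theorem}

\begin{proof}
\emph{Degenerations.} Let $\cW_X$ be the degeneration of $X$ to the normal cone of $\cB$. Its central fiber is $\widetilde X\cup_DP_X$, with $\widetilde X=\operatorname{Bl}_\cB X$.

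For $Y$, take the stacky blowup of $\cY\times\mathbb A^1_s$ along $B\times0$ with weights $(n,n,2,1)$. Let $\cW_Y$ be the proper transform of $\{t=s^{2n}\}$. Transversally to $B$ it is
\[
\Big[\big(\{uv=w^n-\sigma^{2n}\}\setminus0\big)\times\mathbb A^1_\rho\ \big/\ \C^*\Big],\qquad s=\rho\sigma,
\]
where $\rho$ has weight $-1$. It is smooth. The divisor $\rho=0$ is $P_Y$. Since $\{uv=w^n\}\setminus0=(\C^2\setminus0)/\mu_n$, the divisor $\sigma=0$ is $\widetilde X$. So $Y$ degenerates to $\widetilde X\cup_DP_Y$. We work over a small disk, so that each total space retracts to its central fiber.

\emph{Gerbes.} On $\cW_X$ we use the pullback of $\alpha_X$. Let $\Sigma$ be the normal circle bundle of $D$. The kernel of $H_2(Y)\to H_2(\cW_Y)$ is generated by rim tori in $\Sigma$. But $\Sigma$ is an $S^3$-bundle over $\cB$, so $H_2(\Sigma)\to H_2(\cB)$ is injective, and the rim tori are null-homologous. Hence $\alpha_Y$ extends to $\cW_Y$.

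By \eqref{gysin}, the restriction of this extension to $\widetilde X$ differs from the pullback of $\alpha_X$ by $e^{2\pi ic}$, where $c$ is a real combination of components of $D$. We correct it by the same combination of components of $P_Y$, which does not affect $Y$. The two gerbes now agree on $\widetilde X$, and we have the local data of Section \ref{sec:smoothings}.

\emph{Insertions.} Pull $\phi\in\HH(X)$ back to $\cW_X$, and discard sectors contained in the central fiber. This gives classes $\tilde\phi$ on $\widetilde X$ and $\phi_P$ on $P_X$ that agree on $D$. Then $\tilde\phi$ and $\Phi\phi_P$ also agree on $D$. By Mayer-Vietoris they come from a class on $\cW_Y$, and we let $\Psi\phi$ be its restriction to $Y$. We choose these lifts linearly and homogeneously, using the canonical lift for classes from $\cY_0$.

The two degeneration formulas now have the same contributions from $(\widetilde X,D)$. The other contributions agree by Proposition \ref{prop:rel}. So $\Psi$ preserves all invariants. In particular it preserves the pairing, and is injective.

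\emph{Surjectivity.} The pushforward $\HH(D)\to\HH(P_X)$ is injective by the projective bundle formula. By Theorem \ref{thm:local} the same holds for $P_Y$. The cokernels are $\HH(P_X\setminus D)$ and $\HH(P_Y\setminus D)$. The map $\Phi$ identifies them compatibly with restriction to $\Sigma$, because restriction to $\Sigma$ factors through $D$. Now $X$ and $Y$ are obtained by gluing $P_X\setminus D$ and $P_Y\setminus D$ to $X\setminus\cB$ along $\Sigma$. Mayer-Vietoris gives $\dim\HH(X)=\dim\HH(Y)$.
\end{proof}

\section{The Vafa-Witten Conjecture via Gluing}\label{sec:vw}

\subsection{Determinantal Double Covers}\label{sec:covers}

Let $S$ be a smooth projective threefold with line bundles $A_1,\dots,A_r,L$, where $r\ge3$. Assume that every $A_i\otimes A_j\otimes L$ is globally generated, and that $L=\cO_S$ if $r$ is odd. A symmetric matrix with entries $q_{ij}\in H^0(A_i\otimes A_j\otimes L)$ is an $L$-valued quadratic form $q$ on $V=\bigoplus A_i^{-1}$. It defines a double cover
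\[
Y_q=\{w^2=\det q\}\to S.
\]
Let $Y_q^\circ$ be the open set where $q$ has corank at most one. For general $q$ it is smooth, and its complement is a finite set of nodes.

\emph{The spin gerbe.} On $Y_q^\circ$, let $V'$ be the sheaf of sections $x$ of $w^{-1}V$ with $q(x,V)\subset L$. Locally $q=\operatorname{diag}(1,\dots,1,w^2)$, and $V'$ is obtained by dividing the last basis vector by $w$. So $V'$ is a vector bundle with a nondegenerate $L$-valued form, oriented by $w$. The bundle $\PP(V')$ has structure group $PSO(r)$. Take the obstruction to lifting it to $\operatorname{Spin}(r)$, and apply the central character of the spin representation, or of a fixed half-spin representation if $r$ is even. This is the \emph{spin gerbe} $\alpha\in H^2(Y_q^\circ,U(1))$. The construction works in families.

\emph{The nodal threefold.} Let $Y=Y_q$ for general $q$. Let $Y^\natural$ be the blowup of its nodes, a smooth projective threefold. The exceptional quadrics are simply connected. By \eqref{gysin}, $H_2(Y_q^\circ)$ is the group of classes on $Y^\natural$ having degree zero on each of them. For $0\ne\beta\in H_2(S,\Q)$ and $\phi_i\in H^*(S)$, define
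\begin{equation}\label{nodal}
\langle\phi_1,\dots,\phi_k\rangle_{g,\beta}^{Y,\alpha}
=\sum_{\substack{\beta'\in H_2(Y_q^\circ)\\ \beta'\mapsto\beta}}\alpha(\beta')\,\langle\phi_1,\dots,\phi_k\rangle^{Y^\natural}_{g,\beta'}.
\end{equation}
The summands are ordinary GW invariants, indexed by integral classes. By \cite{LR}, they are the invariants of a projective small resolution when one exists. The definition \eqref{nodal} does not require one.

\emph{The orbifold.} Let $f_1,\dots,f_k$ be sections of line bundles whose product is a section of a square $M^2$. Their \emph{orbifold double cover} is locally the stack quotient of $\{y_i^2=f_i\}$ by the even sign changes. Globally, it is the \'etale double cover of the iterated square root stack on which $\prod y_i$ becomes a section of $M$. It is smooth if the divisors are smooth and transverse.

Let $X$ be the orbifold double cover given by the entries of a general diagonal matrix $q$. In this case $V'$ extends over $X$ as an orthogonal sum of line bundles. So $\PP(V')$ has as structure group the finite diagonal subgroup $G\subset PSO(r)$. Thus $X=[\widehat X/G]$ for an \'etale cover $\widehat X$, and $\alpha$ is the \emph{spin discrete torsion}: it is pulled back from the class in $H^2(G,U(1))$ of the projective (half-)spin representation.

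\begin{theorem}\label{thm:vw}
For all $g\ge0$, $0\ne\beta\in H_2(S,\Q)$ and $\phi_i\in H^*(S)$,
\[
\langle\phi_1,\dots,\phi_k\rangle_{g,\beta}^{X,\alpha}=\langle\phi_1,\dots,\phi_k\rangle_{g,\beta}^{Y,\alpha}.
\]
\end{theorem}

To obtain the example of \cite{VW}, take $S=(\PP^1)^3$ and $r=3$, and let $A_i$ be $\cO(2)$ from the $i$th factor. Then $\widehat X$ is the product of the three elliptic curves $y_i^2=f_i$, and $G=\Z_2\times\Z_2$. The preimage of $G$ in $\operatorname{Spin}(3)$ is the quaternion group, so $\alpha$ is the nontrivial discrete torsion. The threefold $Y$ is branched along a $(4,4,4)$ surface. By \cite{HT} it has $4\prod_{i<j}c_1(A_i\otimes A_j)=64$ nodes. By deformation invariance, the theorem also holds for the equisingular deformations of $Y$.

\subsection{Blowing Up a Point}

\begin{lemma}\label{lem:blow}
Let $Z$ be the orbifold double cover of a smooth projective threefold $S'$ along smooth transverse divisors, and let $\alpha$ be a flat gerbe on $Z$. Let $p\in S'$ lie on exactly two of the divisors. Let $Z'$ be the orbifold double cover of $\operatorname{Bl}_pS'$ along the proper transforms, with exceptional divisor $E$. For $0\ne\beta\in H_2(S',\Q)$ and primary insertions from $S'$, the twisted invariants of $Z$ equal those of $Z'$, summed over classes of degree zero on $E$.
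\end{lemma}

\begin{proof}
The divisor $E$ is $\PP(1,1,2)$, which is simply connected. So there are no rim tori, and $\alpha$ extends to $Z'$ and to both degenerations below. Its values on classes of degree zero on $E$ do not depend on the extension.

Degenerating $S'$ to the normal cone of $p$ degenerates $Z$ to $Z'\cup_EQ$. Here $Q$ is the orbifold double cover of $\PP^3$ along two planes, and $c_1(Q)=3E$. Degenerating $Z'$ to the normal cone of $E$ gives $Z'\cup_ER$, with $c_1(R)=3E-E_\infty$. In the second degeneration our classes have degree zero on $E_\infty$.

Suppose that the part of a curve in $Q$ or $R$ has degree $d>0$ on $E$, with $\ell$ contact points. The contact orders are integers, so $\ell\le d$. The virtual dimension of this part is at least $2d+\ell-\sum\operatorname{age}$, with ages taken in $E$. The interior insertions restrict to constants. The relative insertions have total degree at most the sum of the dimensions of their sectors, and every sector of $E$ has $\dim+\operatorname{age}\le2$. A nonzero term would thus require $2d+\ell\le2\ell$, which is impossible.

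Curves lying entirely in $Q$ or $R$ have $\beta=0$. So both sides equal the invariant of $(Z',E)$ with no contact points.
\end{proof}

\subsection{Smoothing One Row at a Time}

\begin{proof}[Proof of Theorem \ref{thm:vw}]
For $1\le m\le r$, consider matrices
\[
q=q_m\oplus\operatorname{diag}(f_{m+1},\dots,f_r)
\]
with an $m\times m$ block $q_m$. Call $q$ \emph{transverse} if it is transverse to the strata defined by the corank of $q_m$ and the vanishing of the $f_j$. By global generation, these matrices form a nonempty Zariski open set.

For such $q$, blow up $S$ at the finitely many points where $q_m$ has corank two. Let $X_m$ be the orbifold double cover along the proper transforms of $\det q_m,f_{m+1},\dots,f_r$. The complement of $Y_q^\circ$ in $X_m$ consists of the exceptional quadrics and a substack of codimension two. So we may define a number $I_m$ by \eqref{nodal}, with $X_m$ in place of $Y^\natural$. By deformation invariance it does not depend on $q$. The theorem says that $I_1=I_r$. We prove that $I_m=I_{m+1}$.

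\emph{The family.} Put $f=f_{m+1}$. Choose a general column $b$, and replace the block $q_m\oplus(f)$ by
\[
\begin{pmatrix}q_m&\sqrt t\,b\\ \sqrt t\,b^{\mathsf T}&f\end{pmatrix},
\qquad\text{with determinant}\quad f\det q_m-t\,b^{\mathsf T}\operatorname{adj}(q_m)\,b.
\]
Let $C$ be the smooth curve $\{\det q_m=f=0\}$. Near a point of $C$, choose a frame with $q_m=\operatorname{diag}(1,\dots,1,x)$, and write $b=(b',z)$. The new block is equivalent to the sum of an identity matrix and
\begin{equation}\label{block}
\begin{pmatrix}x&\sqrt t\,z\\ \sqrt t\,z&y\end{pmatrix},\qquad y=f-t\,b'\cdot b'.
\end{equation}
By Bertini, $z$ has simple zeros $p_i$ on $C$, and they do not lie on the remaining divisors.

For small $t\ne0$, the new block has corank two at points of two kinds. The first are deformations of the corank two points of $q_m$, and the second are the points $x=y=z=0$ near the $p_i$. By \eqref{block}, the new matrix is transverse. Over an \'etale neighborhood $\Delta$ of $t=0$, these points form disjoint sections of $S\times\Delta$. Blow them up. Let $\cY$ be the orbifold double cover along the proper transforms of the new determinant and of $f_{m+2},\dots,f_r$.

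Along $C$, away from the $p_i$, the stack $\cY$ is \'etale locally $w^2=xy-tz^2$ with $z$ a unit. Over $p_i$, in the chart $x=x'z$, $y=y'z$, it is $w^2=x'y'-t$. In the chart $y=y'x$, $z=z'x$ the branch divisor is $y'=tz'^2$, which is smooth over $\Delta$, and the third chart is similar. So $\cY$ is an $A_1$-smoothing. It is split, because its central fiber is $w^2=uv$, where $u$ and $v$ are the proper transforms of $\det q_m$ and $f$.

Its general fiber is $X_{m+1}$. Its orbifold $X_m'$ is obtained from $X_m$ by blowing up the $p_i$ as in Lemma \ref{lem:blow}.

\emph{Admissibility.} Extend the spin gerbe over the exceptional quadrics of $X_{m+1}$, using \eqref{gysin}. A Milnor fiber is an affine quadric $w^2=xy-c^2$, with $c=\sqrt t\,z\ne0$. On it, the isotropic lines of \eqref{block} are $[-c\pm iw:x]$. These are the projections to the two rulings, so they have degree $\pm1$ on the vanishing sphere. Their saturations in $V'$ differ from them by a multiple of the principal divisor $w=0$.

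On the sphere, therefore, $V'$ is the orthogonal sum of a trivial bundle and a hyperbolic plane $M\oplus M^{-1}$ with $\deg M=\pm1$. It has $w_2\ne0$. So $\alpha=-1$ on the vanishing cycle, and $\alpha$ is admissible.

\emph{Conclusion.} The spin gerbe is defined in the family over the $\sqrt t$-disk. Hence the gerbe induced on $X_m'$ restricts to the spin gerbe on $Y_q^\circ$. Apply Theorem \ref{thm:smooth}, and sum over the classes above $\beta$ that have degree zero on all exceptional divisors. On $X_{m+1}$ the sum is $I_{m+1}$. On $X_m'$ it is $I_m$, by Lemma \ref{lem:blow}.
\end{proof}

\subsection{Two Closed Formulas}

\begin{lemma}\label{lem:proj}
Let $G=\mu_n\times\mu_n$ act diagonally on $\PP^m$, and let $\alpha$ generate $H^2(G,U(1))$. Then $\HH([\PP^m/G])=H^*(\PP^m)$, and the twisted primary invariants of genus $g$ are $n^{2g-2}$ times those of $\PP^m$.
\end{lemma}

\begin{proof}
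For $\xi\ne1$, the group $G$ acts trivially on the cohomology of the fixed locus of $\xi$, and acts on $\cL_\xi$ by a nontrivial character. So the twisted sectors vanish. A genus zero curve with untwisted markings carries only the trivial $G$-cover, which gives the statement for $g=0$.

Set the Novikov variable to $1$. Both sides are then homogeneous cohomological field theories with flat unit, and they have the same semisimple genus zero part. By Teleman's theorem \cite{Te}, such a theory is determined by its genus zero part.
\end{proof}

\begin{corollary}\label{cor:examples}
Let $(Y,\alpha)$ be one of the following.
\begin{enumerate}
\item The Artin-Mumford double cover \cite{AM} of $\PP^3$, branched along a general quartic symmetroid, with its spin gerbe. Put $(m,n)=(3,2)$.
\item The $n$th root stack of $\PP^2$ along a smooth cubic, with the gerbe constructed below. Put $m=2$.
\end{enumerate}
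Let $H$ be the hyperplane class. For all $g\ge0$ and $d>0$,
\[
\langle H^{a_1},\dots,H^{a_k}\rangle^{Y,\alpha}_{g,nd}
=n^{2g-2+\sum a_i}\,\langle H^{a_1},\dots,H^{a_k}\rangle^{\PP^m}_{g,d}.
\]
These twisted invariants vanish in degrees not divisible by $n$.
\end{corollary}

\begin{proof}
(1) Take $S=\PP^3$, $r=4$, $A_i=\cO$ and $L=\cO(1)$. Then $X=[\PP^3/G]$, and $\PP^3\to S$ squares the coordinates. The group $G$ is $\Z_2\times\Z_2$, and its generators anticommute in $\operatorname{Spin}(4)$. Apply Theorem \ref{thm:vw} and Lemma \ref{lem:proj}.

(2) Degenerate the cubic $E$ to the coordinate triangle in a general pencil. The root stacks form a split $A_{n-1}$-smoothing with $X=[\PP^2/G]$ and $G=\mu_n\times\mu_n$. The three nodes have the same primitive vanishing circle $\nu\in H_1(E)$, up to sign.

The vanishing sphere over the arc between consecutive roots $w_j,w_{j+1}$ is homologous in $\PP^2\setminus E$ to the rim torus of $\nu$, because $w^n$ winds once around $0$ along this arc. By \eqref{gysin}, $H_2(\PP^2\setminus E)=H_1(E)$, and the kernel of its map to $H_2(Y)$ is $nH_1(E)$. So there is a gerbe $\alpha$ whose value on this torus is a primitive $n$th root of unity. It is admissible.

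We have $H_2(X)=H_2(G)\oplus\Z$. After multiplying $\alpha$ by a suitable $e^{2\pi icH}$, the induced gerbe on $X$ is pulled back from $BG$. By Lemma \ref{lem:theta}(1), an element of $G$ that permutes the sheets of $\tB$ cyclically acts on $\mathcal A$ with order $n$. So this class generates $H^2(G,U(1))$. Apply Theorem \ref{thm:smooth} and Lemma \ref{lem:proj}.
\end{proof}

For example, $H^3$ is twice the class of a point on the Artin-Mumford threefold. The count of conics through two points, weighted by the sign $\alpha$, is therefore $4$.

\end{document}
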